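\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Min}{Min}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CAT}{\ensuremath{\operatorname{CAT}}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\bg}{\mathbf{g}}

\title{A spectral Tits alternative for $\CAT(0)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Kesten's theorem, $k\geq2$ elements of a group generate it freely
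exactly when their adjacency operator has the least possible norm,
$2\sqrt{2k-1}$. We prove that every subgroup of a \CAT(0) group is
either virtually abelian or contains, for all large $k$, tuples whose
norm is arbitrarily close to this value. In a finitely generated
subgroup, independent random walks produce such tuples. There is no
restriction on the dimension, the flats or the local structure of the
space. The proof replaces ping-pong by a version with boundedly many
exceptional directions. We also obtain an actual free subgroup whenever
the Tits angles in the support of the hitting measure omit a value.
The Tits alternative itself is not proved.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Gamma$ act geometrically on a proper \CAT(0) space, and let
$G\leq\Gamma$ be a subgroup which is not virtually abelian. How close
is $G$ to containing a nonabelian free group? The Tits alternative
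predicts that it contains one. We measure closeness by Kesten's
criterion. For $k\geq2$ and $\bg=(g_1,\dots,g_k)\in G^k$, let
\[
 (A_\bg\phi)(g)=\sum_{i=1}^k\bigl(\phi(gg_i)+\phi(gg_i^{-1})\bigr)
 \qquad(\phi\in\ell^2(G)).
\]
Then
\begin{equation}\label{eq:kesten}
 2\sqrt{2k-1}\leq\|A_\bg\|\leq2k .
\end{equation}
Equality holds on the right exactly when $\langle\bg\rangle$ is
amenable, and on the left exactly when $\bg$ is a free basis of
$\langle\bg\rangle$; see \cite{Kes59a,Kes59b}.

Call a probability measure on $G$ \emph{admissible} if it is symmetric
and its support is a finite generating set. Given such a measure,
$\bg_n\in G^k$ denotes the tuple of positions at time $n$ of $k$
independent random walks.

\begin{thmx}[Spectral Tits alternative]\label{thm:main}
Let $\Gamma$ act geometrically on a proper \CAT(0) space, and let
$G\leq\Gamma$. Exactly one of the following holds.
\begin{enumerate}
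\item $G$ is virtually abelian.
\item For all sufficiently large $k$,
\[
 \inf_{\bg\in G^k}\|A_\bg\|=2\sqrt{2k-1}.
\]
\end{enumerate}
In case \textup{(2)}, if $G$ carries an admissible measure, then for all
sufficiently large $k$ the norm $\|A_{\bg_n}\|$ converges in probability
to $2\sqrt{2k-1}$ as $n\to\infty$.
\end{thmx}

The Tits alternative says that the infimum is attained. We do not prove
this, and our threshold for $k$ depends on $G$. Conclusion (2) is
nevertheless much stronger than nonamenability, which is due in this
setting to Adams and Ballmann \cite{AB98}. For instance, it fails in
every group of exponent $N<\infty$: there $\|A_\bg\|$ is at least the
corresponding norm in $\langle x_1,\dots,x_k\mid x_1^N\rangle$, which
exceeds $2\sqrt{2k-1}$. That torsion subgroups of $\Gamma$ are finite was
proved recently by Hou, Izeki, Ji, Karlsson and Wu
\cite[Theorem 1.1]{HIJKW26}.

Free subgroups are known to exist under additional hypotheses on the
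space. Besides the linear case \cite{Tit72} and actions with a rank-one
element \cite{Bal82}, these include cube complexes \cite{SW05},
two-dimensional complexes \cite{OP22}, visibility spaces \cite{JW25},
and certain real-analytic $4$-manifolds \cite{Xie04}. For the group
$\Gamma$ itself they are known for closed Riemannian manifolds
\cite{BE87}, and for geodesically complete spaces without $3$-flats
through Stadler's rank rigidity theorem (see \cite{Sta22}).
The general difficulty is that the dynamics on the boundary is too weak
for ping-pong; compare \cite[Problem 12]{FHT11}. The following weaker
structure is always available.

Let $U=\{x_1^{\pm1},\dots,x_k^{\pm1}\}$ be a set of $2k$ symbols. Given
$\bg$, we let $x_i^{\pm1}$ stand for $g_i^{\pm1}$ in products and in the
action. Two symbols count as distinct even if they have the same value.

\begin{definition*}
Let $D\geq1$ be an integer and let $\tau>0$. A tuple $\bg\in G^k$ is
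\emph{$(D,\tau)$-Schottky} if there is a function $f\colon G\to\R$ such
that, for every $g\in G$:
\begin{enumerate}
\item[(S1)] $f(gu)+f(gv)-2f(g)\geq-\tau$ for all distinct $u,v\in U$;
\item[(S2)] $f(gu)\leq f(g)+1$ for at most $D$ symbols $u\in U$.
\end{enumerate}
\end{definition*}

For a free basis, twice the word length satisfies both conditions with
$D=1$. The name refers to the Schottky sets used for hyperbolic spaces in
\cite{BMSS23,Gou22}. In the next statement, points count as flats, and
\emph{bounded geometry} means that, for some $N$, each ball of radius $2$
is covered by $N$ balls of radius $1$.

\begin{thmx}[Ping-pong with bounded multiplicity]\label{thm:schottky}
Let $X$ be a proper \CAT(0) space of bounded geometry whose Tits boundary
is finite-dimensional. Let a group $G$ with an admissible measure act
isometrically on $X$, fixing no point of $\bd X$ and preserving no flat.
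Then there is $D$ such that, for every $k\geq2$ and $\tau>0$,
\[
 \PP\bigl(\bg_n\text{ is $(D,\tau)$-Schottky}\bigr)\longrightarrow1 .
\]
If $2k-1\geq(D+1)^2$, then $\|A_{\bg_n}\|\to2\sqrt{2k-1}$ in probability.
\end{thmx}

The essential point is that $D$ does not depend on $k$. The action need
not be discrete or faithful. The hypotheses on $X$ hold when its isometry
group is cocompact \cite[Theorem C]{Kle99}. They also hold for Hadamard
manifolds with curvature bounded below, by volume comparison and
\cite[Proposition 2.1]{CL10}.

Our starting point is Schillewaert's paper \cite{Sch26}. It shows that
positive drift makes a single random element nearly straight and, under a
uniform elliptic gap, non-elliptic. Theorem~\ref{thm:schottky} treats many
random elements at once and assumes no gap.

The third result isolates what separates Theorem~\ref{thm:main} from the
Tits alternative. Let $\Lambda\subseteq\bd X$ be the support of the
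hitting measure of the walk, and let $\bar B(\xi,\theta)$ denote a closed
ball for the angular metric $\angle$.

\begin{thmx}[Free subgroups]\label{thm:free}
Let a group $G$ with an admissible measure act isometrically on a proper
\CAT(0) space $X$, fixing no point of $\bd X$ and preserving no flat.
Suppose that
\begin{equation}\label{eq:lens}
 \Lambda\cap\bar B(\xi,\theta)\cap\bar B(\xi',\pi-\theta)=\varnothing
\end{equation}
for some $\xi,\xi'\in\Lambda$ and $\theta\in(0,\pi)$. Then $G$ contains a
free group of rank two. This holds whenever some number in $(0,\pi)$ is
not the angle between two points of $\Lambda$.
\end{thmx}

\paragraph{Further applications.}
Several consequences of the Tits alternative follow from
Theorem~\ref{thm:schottky} alone. Random tuples have asymptotically the
growth rate of a free basis, their Cheeger constant is at least $2k-2D$,
and a subgroup of a \CAT(0) group is unitarisable only if it is virtually
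abelian. See Section~\ref{sec:further}.

\medskip
\paragraph{Method of proof.}
The function $f$ is a rescaled Busemann function centered in $\Lambda$.
Condition (S1) comes from convexity and from Schillewaert's estimate
\cite[Proposition 3.2]{Sch26}, which develops the block interchange of
\cite{HIJKW26}. For (S2) we show that every Busemann function centered in
$\Lambda$ increases linearly along the walk, outside an event of
probability $e^{-cn}$. This uses Izeki's theorem \cite{Ize23}, the ray
approximation of Karlsson and Margulis \cite{KM99}, and a compactness
argument of Furstenberg--Kifer type \cite{FK83,BQ16}. On the other hand,
only $e^{Kn}$ Busemann functions can be distinguished at scale $n$. No one
of them can therefore fail on more than $K/c$ independent walks. Finally,
we turn $f$ into edge weights for the Gabber--Galil inequality
\cite{GG81}. The exceptional directions cost almost nothing once there are
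fewer than about $\sqrt{2k}$ of them.

\section{Background}\label{sec:background}

Throughout, $X$ is a proper \CAT(0) space with basepoint $o$. Unless
stated otherwise, $\bd X$ has the cone topology, in which it is compact
and metrizable.

\subsection{Busemann functions and angles}
For $\eta\in\bd X$, let $c_\eta$ be the unit-speed ray from $o$ to $\eta$,
and let $b_\eta(x)=\lim_{t\to\infty}\bigl(d(x,c_\eta(t))-t\bigr)$. This
function is convex and $1$-Lipschitz, vanishes at $o$, and is jointly
continuous in $(\eta,x)$. For an isometry $g$,
\begin{equation}\label{eq:cocycle}
 b_\eta(gx)-b_\eta(go)=b_{g^{-1}\eta}(x).
\end{equation}
The angular metric is lower semicontinuous in the cone topology, and
$(\bd X,\angle)$ is a complete \CAT(1) space \cite[II.9]{BH99}. Moreover
\cite[Lemma 3.1]{KLM09},
\begin{equation}\label{eq:slope}
 \lim_{t\to\infty}\frac{b_\eta(c_\xi(t))}{t}=-\cos\angle(\eta,\xi).
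\end{equation}

\begin{lemma}[Finite determination]\label{lem:approx}
For $\eta\in\bd X$, $x\in X$ and $T>0$,
\[
 0\leq d(x,c_\eta(T))-T-b_\eta(x)\leq\frac{d(o,x)^2}{2T}.
\]
\end{lemma}
\begin{proof}
The first inequality holds because $d(x,c_\eta(t))-t$ is nonincreasing.
By the \CAT(0) inequality, $\varphi(t)=d(x,c_\eta(t))^2-t^2$ is convex.
Since $\varphi(t)/t\to2b_\eta(x)$, we have
$\varphi(T)-\varphi(0)\leq2Tb_\eta(x)$. Put $y=d(x,c_\eta(T))-T$. Then
$\varphi(T)=y^2+2Ty\geq2Ty$ and $\varphi(0)=d(o,x)^2$, which gives the
second inequality.
\end{proof}

\begin{lemma}[Centers]\label{lem:center}
Suppose that the Tits boundary of $X$ is finite-dimensional. If a group of
isometries preserves a nonempty set $E\subseteq\bd X$ of angular diameter
at most $\pi/2$, then it fixes a point of $\bd X$.
\end{lemma}
\begin{proof}
Closed balls of radius $\pi/2$ are convex. The closed convex hull of $E$
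in $(\bd X,\angle)$ therefore lies in $\bar B(\eta,\pi/2)$ for each
$\eta\in E$. It is a finite-dimensional \CAT(1) space of radius at most
$\pi/2$. By Balser and Lytchak \cite[Proposition 1.4]{BL05}, such a space
has a point fixed by all its isometries.
\end{proof}

\subsection{Drift and the hitting measure}\label{sec:drift}
Let $G$ act isometrically on $X$, fixing no point of $\bd X$ and preserving
no flat. Let $\mu$ be admissible, let $s_1,s_2,\dots$ be independent with
law $\mu$, and put $Z_n=s_1\cdots s_n$. Write
$L=\max\{d(o,so):\mu(s)>0\}$ and let $\ell=\lim d(o,Z_no)/n$ be the almost
sure drift. We use three results.

\begin{enumerate}
\item[(R1)] The drift is positive. Indeed, by Izeki
\cite[Theorem A]{Ize23}, zero drift implies a fixed point in $\bd X$ or
an invariant flat.
\item[(R2)] Almost surely there is a point $\xi_\infty\in\bd X$ with
$d(Z_no,c_{\xi_\infty}(\ell n))=o(n)$ \cite{KM99}. In particular,
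$Z_no\to\xi_\infty$.
\item[(R3)] $d(o,Z_n^2o)/n\to2\ell$ in $L^1$
\cite[Proposition 3.2]{Sch26}.
\end{enumerate}

The \emph{hitting measure} $\nu$ is the law of $\xi_\infty$. It satisfies
$\nu=\sum_s\mu(s)\,s\nu$, so its support $\Lambda$ is $G$-invariant. By
(R2) and \eqref{eq:slope}, almost surely and for every $\eta\in\bd X$,
\begin{equation}\label{eq:exponent}
 \frac{b_\eta(Z_no)}{n}\longrightarrow-\ell\cos\angle(\eta,\xi_\infty).
\end{equation}

\section{The uniform random-walk argument}\label{sec:walk}

In this section $X$, $G$ and $\mu$ satisfy the hypotheses of
Theorem~\ref{thm:schottky}. Busemann functions need not all increase along
the walk; for example, $X$ may have a Euclidean factor. Those centered in
$\Lambda$ do, and they do so uniformly.

\begin{proposition}[Uniform increase]\label{prop:uniform}
There is an integer $m\geq1$ such that
$\min_{\eta\in\Lambda}\EE\,b_\eta(Z_mo)>0$.
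\end{proposition}
\begin{proof}
On $C(\Lambda)$ consider the Markov operator
$P\phi(\eta)=\sum_s\mu(s)\phi(s^{-1}\eta)$ and the function
$F(\eta)=\sum_s\mu(s)b_\eta(so)$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:birkhoff}
 b_\eta(Z_mo)=\sum_{j=0}^{m-1}b_{Z_j^{-1}\eta}(s_{j+1}o),
 \qquad
 \EE\,b_\eta(Z_mo)=\sum_{j=0}^{m-1}P^jF(\eta).
\end{equation}
Suppose that for each $m$ the last sum is nonpositive at some
$\eta_m\in\Lambda$. A weak-$*$ limit point of the probability measures
$\phi\mapsto m^{-1}\sum_{j<m}P^j\phi(\eta_m)$ is $P$-invariant and gives
$F$ a nonpositive integral. The integral of $F$ attains its minimum over
$P$-invariant probability measures at an extreme point $\nu'$. Thus
$\int F\,d\nu'\leq0$.

Since $\nu'$ is extreme, the skew product
\[
 \bigl((s_1,s_2,\dots),\eta\bigr)\longmapsto
 \bigl((s_2,s_3,\dots),s_1^{-1}\eta\bigr)
\]
is ergodic for $\PP\otimes\nu'$ \cite[Proposition 2.14]{BQ16}. The first
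formula in \eqref{eq:birkhoff} is a Birkhoff sum for this map. Hence
$b_\eta(Z_no)/n\to\int F\,d\nu'\leq0$ almost everywhere. By
\eqref{eq:exponent} and $\ell>0$, some $\eta\in\Lambda$ satisfies
$\angle(\eta,\xi)\leq\pi/2$ for $\nu$-almost every $\xi$. Lower
semicontinuity extends this inequality to every $\xi\in\Lambda$.

The set
\[
 E=\{\eta\in\Lambda:\angle(\eta,\xi)\leq\pi/2
       \text{ for all }\xi\in\Lambda\}
\]
is therefore nonempty. It is $G$-invariant, and its diameter is at most
$\pi/2$ because $E\subseteq\Lambda$. Lemma~\ref{lem:center} gives a fixed
point in $\bd X$, a contradiction.
\end{proof}

\begin{corollary}[Large deviations]\label{cor:ld}
There are $a,c>0$ such that, for all sufficiently large $n$,
\[
 \sup_{\eta\in\Lambda}\PP\bigl(b_\eta(Z_no)\leq3an\bigr)\leq e^{-cn}.
\]
\end{corollary}
\begin{proof}
Choose $m$ and $a>0$ with $\EE\,b_\eta(Z_mo)\geq5am$ for all
$\eta\in\Lambda$. Fix $\eta\in\Lambda$ and put
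\[
 Y_j=b_\eta(Z_{(j+1)m}o)-b_\eta(Z_{jm}o).
\]
Then $|Y_j|\leq Lm$. By \eqref{eq:cocycle} and the invariance of $\Lambda$,
the conditional expectation $\bar Y_j$ of $Y_j$ given $s_1,\dots,s_{jm}$ is
at least $5am$.

Let $p=\lfloor n/m\rfloor$. For large $n$, independently of $\eta$, the
inequality $b_\eta(Z_no)\leq3an$ implies
$\sum_{j<p}Y_j\leq3an+Lm\leq4apm$. It then gives
$\sum_{j<p}(Y_j-\bar Y_j)\leq-apm$. These martingale differences are bounded
by $2Lm$, so Azuma's inequality bounds the probability by
$\exp(-a^2p/(8L^2))$.
\end{proof}

Fix these constants $a$ and $c$.

\begin{lemma}[Counting Busemann functions]\label{lem:net}
There is $K>0$ such that, for all sufficiently large $n$, there is a set
$\Lambda_n\subseteq\Lambda$ with $|\Lambda_n|\leq e^{Kn}$ and the following
property. For each $\eta\in\Lambda$, some $\eta'\in\Lambda_n$ satisfies
\[
 |b_\eta(x)-b_{\eta'}(x)|\leq an
 \qquad\text{whenever }d(o,x)\leq Ln.
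\]
\end{lemma}
\begin{proof}
Put $T=\lceil L^2n/a\rceil$. Since $X$ is geodesic and has bounded geometry,
induction on the radius shows that the closed ball of radius $T$ about $o$
is covered by at most $N^T$ unit balls. For each of them which contains a
point $c_{\eta'}(T)$ with $\eta'\in\Lambda$, put one such $\eta'$ in
$\Lambda_n$. Then $|\Lambda_n|\leq e^{Kn}$ for a suitable $K$.

Given $\eta\in\Lambda$, choose $\eta'\in\Lambda_n$ with
$d(c_\eta(T),c_{\eta'}(T))\leq2$. If $d(o,x)\leq Ln$, then
Lemma~\ref{lem:approx} gives
\[
 |b_\eta(x)-b_{\eta'}(x)|\leq2+\frac{L^2n^2}{2T}\leq2+\frac{an}{2},
\]
which is at most $an$ for large $n$.
\end{proof}

\begin{proposition}[Bounded multiplicity]\label{prop:multiplicity}
Put $D=2\lceil K/c\rceil$. For every $k$, the following holds with
probability tending to one: for each $\eta\in\Lambda$, at most $D$ symbols
$u\in U$ of the tuple $\bg_n$ satisfy $b_\eta(uo)\leq2an$.
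\end{proposition}
\begin{proof}
Write $\bg_n=(g_1,\dots,g_k)$ and $D_0=D/2$. Suppose that some
$\eta\in\Lambda$ satisfies $b_\eta(g_io)\leq2an$ for $D_0+1$ indices $i$.
Since $d(o,g_io)\leq Ln$, some $\eta'\in\Lambda_n$ satisfies
$b_{\eta'}(g_io)\leq3an$ for the same indices. The set $\Lambda_n$ is
deterministic and the $g_i$ are independent. By Corollary~\ref{cor:ld}, this
event has probability at most
\[
 e^{Kn}\binom{k}{D_0+1}e^{-c(D_0+1)n}\leq k^{D_0+1}e^{-cn}.
\]
By symmetry of $\mu$, the tuple $(g_1^{-1},\dots,g_k^{-1})$ has the same law,
so the same bound holds for it. Outside the two exceptional events, each
$\eta$ has at most $2D_0$ exceptional symbols.
\end{proof}

\begin{proposition}[Almost convexity]\label{prop:convex}
For every $k$ and $\tau>0$, the following holds with probability tending to
one: for all $\eta\in\bd X$ and all distinct symbols $u,v\in U$ of $\bg_n$,
\[
 b_\eta(uo)+b_\eta(vo)\geq-2a\tau n .
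\]
\end{proposition}
\begin{proof}
If $u$ and $v$ involve different indices, then $u^{-1}v$ has the law of
$Z_{2n}$. Otherwise it has the law of $Z_n^2$. In both cases
$d(uo,vo)/n\to2\ell$ in probability, the second by (R3). Also $d(o,uo)/n$
and $d(o,vo)/n$ tend to $\ell$ in probability. The midpoint $p$ of $[uo,vo]$
satisfies
\[
 d(o,p)^2\leq\tfrac12d(o,uo)^2+\tfrac12d(o,vo)^2-\tfrac14d(uo,vo)^2 .
\]
Hence, with probability tending to one, $d(o,p)\leq a\tau n$ for all the
finitely many pairs $u,v$. On this event,
$b_\eta(uo)+b_\eta(vo)\geq2b_\eta(p)\geq-2a\tau n$ for every $\eta$.
\end{proof}

\section{The spectral estimate}\label{sec:spectral}

The next statement concerns an arbitrary group.

\begin{proposition}\label{prop:norm}
Let $\bg\in G^k$ be $(D,\tau)$-Schottky, put $q=2k-1$, and suppose that
$q\geq(D+1)^2$. Then
\[
 \|A_\bg\|\leq2\sqrt q+D\bigl(q^{\tau/2}-1\bigr).
\]
\end{proposition}
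\begin{proof}
Let $\psi(t)=\max\{-1,\min\{t,1\}\}$. This function is odd, nondecreasing
and $1$-Lipschitz. With $f$ as in the definition, put
\[
 \sigma(g,u)=f(gu)-f(g),\qquad w(g,u)=q^{-\psi(\sigma(g,u))/2}.
\]
Then $w(gu,u^{-1})=w(g,u)^{-1}$. For $\phi\in\ell^2(G)$,
\begin{align*}
 |\langle A_\bg\phi,\phi\rangle|
 &\leq\frac12\sum_{g,u}
   \Bigl(w(g,u)|\phi(g)|^2+w(g,u)^{-1}|\phi(gu)|^2\Bigr)\\
 &=\sum_g|\phi(g)|^2\sum_uw(g,u),
\end{align*}
where we substituted $(gu,u^{-1})$ for $(g,u)$ in the second terms. As
$A_\bg$ is self-adjoint, it suffices to bound $W=\sum_uw(g,u)$ for each $g$.

Fix $g$ and choose $u_0$ minimizing $\sigma(g,\cdot)$. By (S2), all but at
most $D$ symbols have weight $q^{-1/2}$. If $\sigma(g,u_0)\geq0$, then all
weights are at most $1$, and
\[
 W\leq D+\frac{q+1}{\sqrt q}\leq D+1+\sqrt q\leq2\sqrt q .
\]

Suppose that $\sigma(g,u_0)<0$, and put $x=w(g,u_0)\in[1,\sqrt q]$. By (S1),
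each of the other $q$ symbols satisfies
$\sigma(g,u)\geq-\sigma(g,u_0)-\tau$, and so has weight at most
$q^{\tau/2}/x$. At least $q-D$ of them have weight $q^{-1/2}$. Thus
\[
 W\leq x+\frac{Dq^{\tau/2}}{x}+\frac{q-D}{\sqrt q}.
\]
The right-hand side is convex in $x$, so we need only evaluate it at the
endpoints. At $x=\sqrt q$ it equals
\[
 2\sqrt q+\frac{D(q^{\tau/2}-1)}{\sqrt q}.
\]
At $x=1$ it is at most
\[
 (1+D)+D(q^{\tau/2}-1)+\sqrt q\leq2\sqrt q+D(q^{\tau/2}-1).
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schottky}]
Take $D$ from Proposition~\ref{prop:multiplicity}. Fix $\eta\in\Lambda$ and
put $f(g)=b_\eta(go)/(2an)$. By \eqref{eq:cocycle},
\[
 f(gu)-f(g)=\frac{b_{g^{-1}\eta}(uo)}{2an},
 \qquad g^{-1}\eta\in\Lambda .
\]
Propositions~\ref{prop:convex} and \ref{prop:multiplicity} hold
simultaneously for all points of $\Lambda$. They therefore give (S1) and (S2)
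for every $g\in G$, with probability tending to one. Since $\tau$ is
arbitrary, the last assertion follows from Proposition~\ref{prop:norm} and
\eqref{eq:kesten}.
\end{proof}

\section{Geometric actions}\label{sec:geometric}

For geometric actions, fixed points at infinity can be removed by passing to
a centralizer. We use the following standard facts about a group $\Gamma$
acting geometrically on $X$.

Virtually solvable subgroups are finitely generated and virtually abelian,
and ascending chains of virtually abelian subgroups stabilize
\cite[II.7.5 and II.7.8]{BH99}. An element $z$ of infinite order is axial,
and its minimal set splits as $\Min(z)=Y\times\R$. If $Z_\Gamma(z)$ denotes
its centralizer, then $Z_\Gamma(z)/\langle z\rangle$ acts geometrically on
$Y$ \cite[Section 3]{Rua01}. The maximal dimension $r(X)$ of a flat in $X$ is
finite, and $r(Y)<r(X)$.

\begin{proposition}\label{prop:geometric}
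Let $\Gamma$ act geometrically on $X$, and let $G\leq\Gamma$ be a subgroup
with an admissible measure $\mu$. If $G$ is not virtually abelian, then the
conclusions of Theorem~\ref{thm:schottky} hold for $(G,\mu)$.
\end{proposition}
\begin{proof}
We use induction on $r(X)$, assuming the statement for all smaller values.
If $G$ preserved a flat, it would act properly on it and would be virtually
abelian by Bieberbach's theorem. Hence, if $G$ fixes no point of $\bd X$,
Theorem~\ref{thm:schottky} applies.

Suppose that $G$ fixes $\xi\in\bd X$, and let $S$ be the support of $\mu$.
By cocompactness, choose $\gamma_j\in\Gamma$ and $R>0$ with
$d(\gamma_jo,c_\xi(j))\leq R$ for all $j\geq1$. For $s\in S$, the rays $c_\xi$
and $sc_\xi$ are asymptotic, so
\[
 d(o,\gamma_j^{-1}s\gamma_jo)\leq2R+d(o,so).
\]
By properness, the tuple $(\gamma_j^{-1}s\gamma_j)_{s\in S}$ takes the same
value for infinitely many $j$. For two such indices,
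$\gamma_j\gamma_{j'}^{-1}$ centralizes $G$. Since $\gamma_jo\to\xi$, the
centralizer of $G$ in $\Gamma$ is infinite. It contains an element $z$ of
infinite order by \cite[Theorem 1.1]{HIJKW26}.

Let $\bar G$ be the image of $G$ in $Z_\Gamma(z)/\langle z\rangle$. If
$\bar G$ were virtually abelian, then $G$ would be virtually solvable and
hence virtually abelian. Since $r(Y)<r(X)$, the induction hypothesis applies
to $\bar G$ and the image of $\mu$.

The image of $\bg_n$ is the corresponding random tuple in $\bar G$. A tuple
whose image is $(D,\tau)$-Schottky is itself $(D,\tau)$-Schottky, as one sees
by composing $f$ with $G\to\bar G$. This proves the first conclusion, and
Proposition~\ref{prop:norm} gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is virtually abelian, then $\|A_\bg\|=2k$ for all $\bg$, so (2) fails.
Otherwise, since $G$ is countable, the chain condition gives a finitely
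generated subgroup which is not virtually abelian. The norm of $A_\bg$ is the
same in any subgroup containing $\bg$. Proposition~\ref{prop:geometric}
therefore proves (2), as well as the statement about random tuples.
\end{proof}

\section{Free subgroups}\label{sec:free}

This section uses only the hypotheses of Theorem~\ref{thm:free}. The first
lemma is the known $\pi$-convergence property; see \cite{BB08,PS09}. We
include its short proof.

\begin{lemma}\label{lem:pi}
Let $h_n$ be isometries with $h_no\to\xi$ and $h_n^{-1}o\to\xi'$, where
$\xi,\xi'\in\bd X$. If $\eta_n\to\eta$ and $h_n\eta_n\to\zeta$ in $\bd X$, then
\[
 \angle(\xi,\zeta)+\angle(\xi',\eta)\leq\pi .
\]
\end{lemma}
\begin{proof}
Fix $t>0$. The function $b_{h_n\eta_n}$ is convex on $[o,h_no]$. Its increase
over the first subsegment of length $t$ is therefore at most its increase
over the last one. By \eqref{eq:cocycle} and continuity, letting $n\to\infty$
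gives
\[
 b_\zeta(c_\xi(t))\leq-b_\eta(c_{\xi'}(t)).
\]
Divide by $t$ and apply \eqref{eq:slope}. This yields
$-\cos\angle(\xi,\zeta)\leq\cos\angle(\xi',\eta)$.
\end{proof}

\begin{lemma}\label{lem:dual}
For all $\xi,\xi'\in\Lambda$ there are $h_n\in G$ with $h_no\to\xi$ and
$h_n^{-1}o\to\xi'$.
\end{lemma}
\begin{proof}
Write $Z_{2n}=Z_nB_n$ and fix a metric on the compact space $X\cup\bd X$. By
(R2), the distance between $Z_{2n}o$ and $Z_no$ in this metric tends to zero
in probability. The pair $(B_n^{-1},Z_{2n}^{-1})$ has the same law as
$(Z_n,Z_{2n})$, so the same holds for $Z_{2n}^{-1}o$ and $B_n^{-1}o$. Since
$Z_n$ and $B_n$ are independent, $(Z_{2n}o,Z_{2n}^{-1}o)$ converges in law to
$\nu\otimes\nu$. The point $(\xi,\xi')$ lies in the support of this measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
After exchanging $\xi$ and $\xi'$, we may assume $\theta\leq\pi/2$. Let
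$\Omega\subseteq\Lambda^2$ be the set of pairs satisfying \eqref{eq:lens}. It
is nonempty and $G$-invariant. It is open, because $\Lambda$ is compact and
the angle is lower semicontinuous. Hence $(\nu\otimes\nu)(\Omega)>0$.

For a two-sided sequence of increments, the limits of $s_1\cdots s_no$ and
$s_0^{-1}s_{-1}^{-1}\cdots s_{-n}^{-1}o$ form a pair with law $\nu\otimes\nu$.
The shift translates this pair by $s_1^{-1}$. Ergodicity of the shift shows
that $\Omega$ has full measure. We can therefore choose
$\xi_1,\dots,\xi_4\in\Lambda$ with $(\xi_i,\xi_j)\in\Omega$ for all $i\neq j$.

The compact sets $\Lambda\cap\bar B(\xi_i,\theta)$ are pairwise disjoint, since
$\theta\leq\pi-\theta$. Choose pairwise disjoint compact neighborhoods $V_i$ of
them in $\Lambda$ such that
\[
 V_i\cap\bar B(\xi_j,\pi-\theta)=\varnothing\qquad(i\neq j).
\]
By Lemma~\ref{lem:dual}, take $h_n\in G$ with $h_no\to\xi_1$ and
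$h_n^{-1}o\to\xi_2$. If $\eta_n\in V_1\cup V_3\cup V_4$, then
Lemma~\ref{lem:pi} places every limit point of $h_n\eta_n$ in
$\Lambda\cap\bar B(\xi_1,\theta)$. Arguing in the same way for the inverses, we
find that $h=h_n$, for large $n$, satisfies
\[
 h(V_1\cup V_3\cup V_4)\subseteq V_1,\qquad
 h^{-1}(V_2\cup V_3\cup V_4)\subseteq V_2 .
\]
The pair $(\xi_3,\xi_4)$ gives an element $h'$ with the analogous property. By
ping-pong, $h$ and $h'$ freely generate a free group.

For the last assertion, let $Z_n'$ be an independent copy of the walk. Then
$d(Z_no,Z_n'o)/n\to2\ell$ in probability. By (R2) and \cite[II.9.8]{BH99}, the
two limit points are almost surely at angle $\pi$. Choose $\xi,\xi'\in\Lambda$
with $\angle(\xi,\xi')=\pi$. By the triangle inequality, a point of the
intersection in \eqref{eq:lens} is at angle exactly $\theta$ from $\xi$. The
intersection is thus empty if $\theta$ is an omitted value.
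\end{proof}

\begin{remark}[The remaining obstruction]
If $G$ has no free subgroup, then any two antipodal points of $\Lambda$ have
points of $\Lambda$ between them at every distance. Such points could allow the
slope of a Busemann function to decrease slowly along one very long word, by a
small amount at each letter. Condition (S2) says that this can continue along
at most $D$ of the $2k$ letters at each step. That is enough to control the
spectrum, but it does not exclude a relation.
\end{remark}

\section{Further consequences}\label{sec:further}

Let $(G,\mu)$ be as in Theorem~\ref{thm:schottky} or
Proposition~\ref{prop:geometric}, and let $D$ be the resulting constant.

\begin{corollary}[Growth]\label{cor:growth}
Suppose that $2k-1\geq(D+1)^2$. The exponential growth rate $v_n$ of
$\langle\bg_n\rangle$ with respect to $\bg_n$ converges in probability to
$\log(2k-1)$.
\end{corollary}
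\begin{proof}
Clearly $v_n\leq\log(2k-1)$. By \cite[Theorem 1.1]{GMM15},
\[
 \frac{\|A_{\bg_n}\|}{2k}\geq\frac1{\cosh(v_n/2)}.
\]
The left-hand side converges in probability to $\sqrt{2k-1}/k$, which equals
$1/\cosh\bigl(\tfrac12\log(2k-1)\bigr)$.
\end{proof}

\begin{corollary}[Isoperimetry]\label{cor:cheeger}
For every $k$, with probability tending to one, every finite set
$F\subseteq G$ satisfies
\[
 \bigl|\{(g,u)\in F\times U:gu\notin F\}\bigr|\geq(2k-2D)|F|
\]
for the tuple $\bg_n$.
\end{corollary}
\begin{proof}
Suppose that $g,gu\in F$. The function $f$ is nonincreasing along at least one
of the pairs $(g,u)$ and $(gu,u^{-1})$. By (S2), at most $D|F|$ pairs starting
in $F$ have this property. So at most $2D|F|$ pairs have both endpoints in $F$.
\end{proof}

A group is \emph{unitarisable} if each of its uniformly bounded
representations on a Hilbert space is similar to a unitary one. The link with
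isoperimetry used below is due to Gerasimova, Gruber, Monod and Thom
\cite{GGMT20}.

\begin{corollary}[Unitarisability]\label{cor:unitarisable}
The group $G$ is not unitarisable. Consequently, a subgroup of a \CAT(0) group
is unitarisable if and only if it is virtually abelian.
\end{corollary}
\begin{proof}
Suppose that $G$ is unitarisable. By Bo\.zejko and Fendler \cite{BF91}, there is
a constant $C$ with the following property. If $\phi\colon G\to\mathbb C$
satisfies $\phi(g^{-1}h)=\alpha(g,h)+\beta(g,h)$ for all $g,h$, then
\[
 \|\phi\|_2\leq C\Bigl(\sup_g\sum_h|\alpha(g,h)|
                     +\sup_h\sum_g|\beta(g,h)|\Bigr).
\]
Take a $(D,1)$-Schottky $k$-tuple, and let $\phi(g)$ be the number of symbols
with value $g$. Then $\|\phi\|_2^2\geq2k$. Let $\alpha(g,h)$ equal
$\phi(g^{-1}h)$ when $f(h)\leq f(g)$ and zero otherwise, and let $\beta$ be the
remainder. By (S2), both suprema are at most $D$. Hence $\sqrt{2k}\leq2CD$ for
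all $k$, which is impossible.

Unitarisability passes to subgroups, and amenable groups are unitarisable. The
second assertion now follows as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
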